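\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\up}{{\uparrow}}
\newcommand{\down}{{\downarrow}}
\DeclareMathOperator{\Link}{Link}
\DeclareMathOperator{\Star}{Star}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm: profinite}}
\newtheorem*{thmB}{Theorem \ref{thm: soluble}}
\newtheorem*{thmC}{Corollary \ref{cor: sigma}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
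\newtheorem{remark}[theorem]{Remark}

\title{Even Artin groups: finite quotients and actions on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An Artin group is even if all the labels of its defining graph are even. We study these groups by letting their two-generator standard subgroups act on profinite trees and on ordinary trees.

We first prove that even Artin groups are profinitely rigid among all Artin groups: an Artin group with the same finite quotients as an even one has the same labelled graph. More generally, the finite soluble quotients of an arbitrary Artin group determine the labelled graph obtained by contracting its odd edges.

We then disprove the $\Sigma^1$-conjecture of Almeida and Kochloukova, by means of an even Artin group on four generators.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a finite simplicial graph in which every edge $rs$ carries an integer label $m_{rs}\geq 2$. Its Artin group is
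\[
A(\Gamma)=\langle\, V(\Gamma)\mid \underbrace{rsr\cdots}_{m_{rs}}=\underbrace{srs\cdots}_{m_{rs}}\ \text{ for every edge } rs\,\rangle .
\]
The graph and the group are \emph{even} if all labels are even. When all labels equal $2$ we obtain a right-angled Artin group (RAAG). Like RAAGs, even Artin groups retract onto the subgroup generated by any set of vertices.

For RAAGs one can pass between the graph and the group in both directions. The group determines the graph \cite{Droms}, and so does each of its pro-$p$ completions \cite{KW}. Conversely, one can read off the graph which homomorphisms to $\Z$ have finitely generated kernel \cite{MV}. This article is about the same two questions for even Artin groups.

The first question is which Artin groups can be recognised, among all Artin groups, from their finite quotients. Liu \cite{Liu} recently proved that RAAGs can, and the spherical and affine types are studied in \cite{GHP,HNRSV}. For even Artin groups, earlier work relies mainly on nilpotent quotients. Blasco-Garc\'ia and Paris \cite{BGP}, who conjectured that isomorphic even Artin groups have isomorphic graphs, used the lower central series to treat labels in $\{2c\}\cup\{2d^i\mid i\geq1\}$ with $c,d$ coprime. Escart\'in Ferrer, Leoni and Mart\'inez P\'erez \cite{ELMP} described the pro-$p$ completions. Nilpotent quotients treat each prime separately, and they do not determine the graph (Example \ref{ex: sharp}). We show that the finite quotients do.

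\begin{thmA}[Profinite rigidity]
Let $\Gamma$ be an even labelled graph and let $\Gamma'$ be any labelled graph. Then $A(\Gamma)$ and $A(\Gamma')$ have isomorphic profinite completions if and only if $\Gamma\cong\Gamma'$ as labelled graphs.
\end{thmA}

No residual finiteness is assumed. The theorem follows from a result on arbitrary Artin groups. Write $\overline\Gamma$ for the even graph obtained from $\Gamma$ by contracting the edges with odd label, deleting loops, and merging parallel edges into one edge labelled by the greatest common divisor.

\begin{thmB}[Soluble quotients]
Let $\Gamma$ and $\Gamma'$ be labelled graphs. If $A(\Gamma)$ and $A(\Gamma')$ have isomorphic prosoluble completions, then $\overline\Gamma\cong\overline{\Gamma'}$ as labelled graphs.
\end{thmB}

On the way we note that the method of \cite{BGP} answers the question on pro-$p$ completions asked in the introduction of \cite{Liu}, see Corollary \ref{cor: pro-p}.

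The second question concerns the Bieri--Neumann--Strebel invariant $\Sigma^1$. An epimorphism $\chi$ onto $\Z$ has finitely generated kernel exactly when $[\chi]$ and $[-\chi]$ both lie in $\Sigma^1$ \cite{BNS}. The \emph{living subgraph} of a non-zero $\chi\colon A(\Gamma)\to\mathbb R$ is obtained by deleting the vertices where $\chi$ vanishes and the edges $rs$ with even label greater than $2$ and $\chi(r)=-\chi(s)$. Meier, Meinert and VanWyk \cite{MMV} proved that $[\chi]\in\Sigma^1$ if this subgraph is connected and every other vertex has a neighbour in it. The \emph{$\Sigma^1$-conjecture} of Almeida and Kochloukova \cite{AK} asserts the converse. Among the known cases are graphs of circuit rank at most two \cite{AK,Almeida} and even graphs with no cycle of even length all of whose labels exceed $2$ \cite{Koch}; see \cite{Escartin} for further families. We give what is, to our knowledge, the first counterexample.

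\begin{thmC}[The $\Sigma^1$-conjecture is false]
Let $\Gamma$ be the complete graph on $x_1,x_2,y_1,y_2$ in which $x_1x_2$ and $y_1y_2$ have label $2$, the edge $x_2y_2$ has label $6$, and the other three edges have label $4$. The character with $\chi(x_i)=-1$ and $\chi(y_i)=1$ has disconnected living subgraph, but $[\chi]\in\Sigma^1(A(\Gamma))$.
\end{thmC}

Our method comes from the work of Casals-Ruiz, Pintonello and Zalesskii \cite{CPZ} on pro-$\mathcal C$ RAAGs. They use retractions to define supports, and actions on profinite trees to control elements that commute. The endpoints of an edge $rs$ of $\Gamma$ need not commute, but both commute with $(rs)^{m_{rs}}$, and this is enough. In Section \ref{sec: dihedral} we deduce that an isomorphism between prosoluble completions of Artin groups preserves the kernel of the natural map onto a prosoluble RAAG. In Sections \ref{sec: kernel} and \ref{sec: graph} we recover the graph from the characters that occur in this kernel. They form a variant of the characteristic varieties of \cite{DPS}. Section \ref{sec: sigma}, which can be read independently, uses the same central elements to carry axes along the edges of $\Gamma$, as is done for commuting generators in \cite{GH} and \cite[Section 6]{CPZ}.

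\section{Basics on graphs and characters}

Subgroups of profinite groups are closed and homomorphisms between them are continuous. We write $A_\Gamma$ for the prosoluble completion of $A(\Gamma)$.

The following notation is used until the end of Section \ref{sec: graph}. The vertex set of $\overline\Gamma$ is $V$, and $\bar s\in V$ is the image of $s\in V(\Gamma)$. Vertices with the same image are conjugate in $A(\Gamma)$. The label of an edge $e$ of $\overline\Gamma$ is $2k_e$, and $\Delta$ is the graph $\overline\Gamma$ without its labels. The RAAG on $\Delta$ is $G(\Delta)$, and its prosoluble completion is $G_\Delta$. The map $s\mapsto\bar s$ defines epimorphisms $A(\Gamma)\to A(\overline\Gamma)\to G(\Delta)$, and we put
\[K_\Gamma=\ker(A_\Gamma\to G_\Delta).\]
Both $A_\Gamma$ and $G_\Delta$ have abelianisation $\Zh^V$. The corresponding objects for a second graph $\Gamma'$ carry a prime.

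\subsection*{Linear algebra on a graph}

\begin{definition}[Domination]
For vertices of a graph, write $u\leq v$ if $\Link(u)\subseteq\Star(v)$. This is a preorder, see \cite[Lemma 3.1]{BGP}. We write $[u]$ for the equivalence class of $u$, and put $\up u=\{v\mid u\leq v\}$ and $\down u=\{v\mid v\leq u\}$. An \emph{upper set} is a union of sets $\up u$.
\end{definition}

Interchanging two equivalent vertices is a graph automorphism, and hence so is every permutation that preserves each class.

Let $\F$ be a field and let $R(\Delta)\subseteq\bigwedge^2\F^V$ be spanned by the elements $u\wedge v$ with $uv$ an edge. We say that $\alpha,\beta\in\F^V$ \emph{commute} if $\alpha\wedge\beta\in R(\Delta)$, that is, if $\alpha_u\beta_v=\alpha_v\beta_u$ for all non-adjacent $u,v$. Let $C(\alpha)$ be the space of vectors commuting with $\alpha$. These equations give
\begin{align}
C(\alpha)&\subseteq\F\alpha\oplus\F^{\Link(u)}&&\text{for every }u\in\supp\alpha,\label{eq: bound}\\
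C(\alpha)&=\F^J,\quad J=\textstyle\bigcap_{u\in\supp\alpha}\Star(u),&&\text{if $\supp\alpha$ is a clique.}\label{eq: clique}
\end{align}

\begin{lemma}[Diagonal blocks]\label{lem: blocks}
Let $(\alpha^u)_{u\in V}$ be a basis of $\F^V$ with $\supp\alpha^u\subseteq\up u$ for all $u$. Then $\supp\alpha^u$ meets $[u]$. For $u\neq v$ there are distinct $u_1\in[u]$ and $v_1\in[v]$ such that the minor of $\alpha^u,\alpha^v$ in the coordinates $u_1,v_1$ is non-zero.
\end{lemma}

\begin{proof}
The matrix of the basis is block triangular with respect to the classes, so its diagonal blocks are invertible. This proves the first claim, and the second when $[u]=[v]$. Otherwise we may assume $u\not\leq v$, so that $\alpha^u$ vanishes on $[v]$. Any $u_1\in[u]\cap\supp\alpha^u$ and $v_1\in[v]\cap\supp\alpha^v$ will then do.
\end{proof}

The next lemma is a version of the argument of \cite{KMNR}, see also \cite[Section 4]{BGP}.

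\begin{lemma}[Triangular form]\label{lem: triangular}
Let $M\colon\F^V\to\F^{V'}$ be a linear isomorphism whose exterior square maps $R(\Delta)$ onto $R(\Delta')$. Let $\tau\colon V\to V'$ be any bijection with $\tau u\in\supp Mu$ for all $u$. Then $\tau$ is a graph isomorphism, and $M\F^W=\F^{\tau W}$ for every upper set $W$.
\end{lemma}

Such a bijection always exists, since $\det M\neq0$.

\begin{proof}
The two graphs have equally many edges. By \eqref{eq: bound} and \eqref{eq: clique} we have $|\Star(u)|=\dim C(Mu)\leq|\Star(\tau u)|$, and summing over $u$ shows that equality holds. Thus $Mu$ commutes with every vertex of $\Link(\tau u)$, which by \eqref{eq: clique} means that $\supp Mu\subseteq\up\tau u$.

If $uv$ is an edge, then $Mu$ and $Mv$ commute, so the vertices of $[\tau u]$ and $[\tau v]$ given by Lemma \ref{lem: blocks} are adjacent. Hence $\tau u$ and $\tau v$ are adjacent, and $\tau$ is an isomorphism. It follows that $M\F^W\subseteq\F^{\tau W}$ for every upper set $W$, and the dimensions agree.
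\end{proof}

For a prime $p$ and $i\geq1$, let $\Delta(p^i)$ be the graph on $V$ formed by the edges $e$ with $p^i\nmid k_e$.

\begin{corollary}[Pro-$p$ completions]\label{cor: pro-p}
Let $M\colon\Z_p^V\to\Z_p^{V'}$ be induced by an isomorphism between the pro-$p$ completions of $A(\Gamma)$ and $A(\Gamma')$. Then there is an isomorphism $\tau\colon\Delta\to\Delta'$ such that
\begin{enumerate}
\item $k_e$ and $k'_{\tau e}$ have the same $p$-adic valuation for every edge $e$;
\item $M\Z_p^W=\Z_p^{\tau W}$ for every upper set $W$ of $\Delta$;
\item $M\F_p^W=\F_p^{\tau W}$ for every upper set $W$ of $\Delta(p)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In a pro-$p$ quotient, the endpoints of an odd edge generate a subgroup with procyclic abelianisation. So they commute, and are therefore equal. The relator of an edge $rs$ with label $2k$ is congruent to $[r,s]^k$ modulo $\gamma_3$. Hence the kernel of the commutator map $\bigwedge^2\Z_p^V\to\gamma_2/\gamma_3$ is the module $R$ spanned by the elements $k_{uv}\,u\wedge v$, and $M$ carries $R$ to $R'$.

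Now $R\otimes\Q_p=R(\Delta)$, and $\{\omega\mid p^{i-1}\omega\in R\}$ reduces modulo $p$ to $R(\Delta(p^i))$. Choose $\tau$ from a non-zero term of $\det M$ modulo $p$. Lemma \ref{lem: triangular} applies with this one $\tau$ to $\Delta$ over $\Q_p$ and to every $\Delta(p^i)$ over $\F_p$.
\end{proof}

\subsection*{Characters}

Let $T=\Hom(\Zh^V,\Q/\Z)=(\Q/\Z)^V$, and let $m$ be the product of the labels of $\Gamma$.

\begin{definition}[Flats and generic points]
A \emph{flat} is a coset of a divisible subgroup of $T$. A \emph{form} is a vertex $u\in V$ or a sum $u+v$ with $uv$ an edge of $\Delta$; we also regard forms as functions on $T$. A point $\chi$ of a flat $\Y$ is \emph{generic} if $2m\chi(n)\neq0$ for every form $n$ that is not constant on $\Y$.
\end{definition}

Proper subgroups of a divisible group have infinite index. By B.\,H.~Neumann's lemma, a group is not covered by finitely many cosets of subgroups of infinite index, so every flat has generic points.

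\begin{definition}[Dead edges]
Let $\chi\in T$. An edge $rs$ of $\Gamma$ with label $2k$ is \emph{dead} if $\chi(\bar r)+\chi(\bar s)$ is non-zero and killed by $k$. An edge $rs$ with odd label is \emph{dead} if $\chi(\bar r)$ has order $2n$ for a divisor $n>1$ of $m_{rs}$. An edge $uv$ of $\Delta$ is \emph{dead} if all edges of $\Gamma$ above it are, that is, if $\chi(u+v)\neq0=k_{uv}\chi(u+v)$. We call $\chi$ \emph{regular} if no odd edge is dead.
\end{definition}

\begin{remark}\label{rem: generic}
Let $\chi$ be generic in $\Y$. If $\chi(u)=0$, or if a dead edge of $\Gamma$ has both endpoints above $u$, then $u$ is constant on $\Y$. If a dead edge lies above $uv$, then $u+v$ is constant on $\Y$. In particular, $\chi$ is regular if $\Y$ contains a character of prime power order, and no edge is dead if $0\in\Y$.
\end{remark}

For each prime $q$ identify the prime-to-$q$ part of $\Q/\Z$ with the multiplicative group of $\K=\overline{\F}_q$. Suppose that $q$ divides neither $2m$ nor the order of $\chi$. Then $\chi$ defines a one-dimensional module $\K_\chi$, on which $u\in V$ acts by a scalar $\xi_u$. Put $\lambda_u=\xi_u-1$. A derivation $\delta$ from the free group on $V(\Gamma)$ to $\K_\chi$ takes the following value on the relator of an edge $rs$, where $u=\bar r$ and $v=\bar s$:
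\begin{equation}\label{eq: fox}
\begin{cases}
\big(1+\xi_u\xi_v+\dots+(\xi_u\xi_v)^{k-1}\big)\big(\lambda_u\delta(s)-\lambda_v\delta(r)\big)&\text{if }m_{rs}=2k,\\
\big(1-\xi_u+\dots+\xi_u^{m_{rs}-1}\big)\big(\delta(r)-\delta(s)\big)&\text{if $m_{rs}$ is odd.}
\end{cases}
\end{equation}
In both cases the first factor vanishes exactly when the edge is dead.

\section{Dihedral subgroups of prosoluble RAAGs}\label{sec: dihedral}

For $W\subseteq V$, let $G_W$ be the subgroup of $G=G_\Delta$ generated by $W$, and let $\Link(W)$ be the set of vertices outside $W$ that are adjacent to all of $W$. We use the following results for the class of finite soluble groups.

\begin{theorem}[{\cite[Lemmas 3.4 and 4.1, Theorems 3.11 and 5.1]{CPZ}}]\label{thm: CPZ}\
\begin{enumerate}
\item The group $G$ is torsion-free. Each $G_W$ is the prosoluble RAAG on the subgraph spanned by $W$, and killing the other generators is a retraction $G\to G_W$.
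\item If $g\in G_W$ is not conjugate into $G_U$ for any $U\subsetneq W$, then $C_G(g)\leq G_W\times G_{\Link(W)}$.
\item If in addition $W=V$ and $\Delta$ is not a join, then $C_G(g)$ is projective.
\end{enumerate}
\end{theorem}

The last two statements come from the standard profinite tree of the proper splitting
\begin{equation}\label{eq: HNN}
G=\mathrm{HNN}(G_{V\smallsetminus\{v\}},G_{\Link(v)},\mathrm{id}).
\end{equation}

Let $S\subseteq G$. If $S\subseteq G_W$ and a conjugate of $S$ lies in $G_U$, then retracting onto $G_W$ shows that a conjugate of $S$ lies in $G_{U\cap W}$. So there is a least set $\Omega(S)$ such that $S$ is conjugate into $G_{\Omega(S)}$, as in \cite[Lemma 3.6]{CPZ}. It contains the support of the image in $\Zh^V$ of every element of $S$.

Suppose that $S$ is a subgroup, and conjugate it into $G_\Omega$, where $\Omega=\Omega(S)$. Let $\Omega_1,\dots,\Omega_l$ be the connected components of the non-adjacency relation on $\Omega$, so that $G_\Omega=\prod_jG_{\Omega_j}$. A subscript $j$ denotes the projection to $G_{\Omega_j}$. For $g\in S$ we have $g_j=1$ if and only if $\Omega(g)\cap\Omega_j=\varnothing$.

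\begin{lemma}[Two generators with a central power]\label{lem: dihedral}
Let $S=\langle g,h\rangle\leq G$ and suppose that $(gh)^n$ is central in $S$ for some $n\geq1$. Then for each $j$:
\begin{enumerate}
\item the image of $S_j$ in $\Z_p^{\Omega_j}$ is procyclic for every prime $p$;
\item if $gh$ has non-zero image in $\Z_p^{\Omega_j}$ for every $p$, then $S_j\to\Zh^{\Omega_j}$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x=g_jh_j$. If $x=1$ there is nothing to prove. Otherwise $x^n$ is a non-trivial central element of $S_j$. With $W=\Omega(x^n)$, Theorem \ref{thm: CPZ}(2) shows that $S_j$ is conjugate in $G_{\Omega_j}$ into $G_{W\cup\Link(W)}$, the link being taken in $\Omega_j$. By minimality $\Omega_j=W\cup\Link(W)$, and since $\Omega_j$ is not a join, $W=\Omega_j$. So $S_j$ is projective, and its Sylow subgroups are free pro-$p$ groups.

If $x$ has zero image in $\Z_p^{\Omega_j}$, then the image of $S_j$ is generated by that of $h_j$. If not, the $p$-part of $x^n$ is a non-trivial central element of every Sylow $p$-subgroup $P$ of $S_j$. Then $P\cong\Z_p$, and $P$ maps isomorphically onto the image of $S_j$ in $\Z_p^{\Omega_j}$. This proves (1). Under the hypothesis of (2), the kernel meets every Sylow subgroup trivially, so it is trivial.
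\end{proof}

The group $S$ can be non-abelian, as the subgroups $\Z_3\rtimes\Z_2$ of a free prosoluble group show. To exclude this we need information at all primes at once.

\begin{lemma}[Triangular homomorphisms]\label{lem: factor}
Let $\psi\colon A(\Gamma)\to G_\Delta$ be a homomorphism. Suppose that the induced endomorphism $M$ of $\Zh^V$ is invertible and that $\supp Mu\subseteq\up u$ for all $u\in V$. Then $\psi$ factors through $G(\Delta)$.
\end{lemma}

\begin{proof}
For an edge $rs$ of $\Gamma$ put $g=\psi(r)$, $h=\psi(s)$, $u=\bar r$ and $v=\bar s$. Lemma \ref{lem: dihedral} applies to $S=\langle g,h\rangle$. If $|\Omega_j|\geq2$, say that $u$ is \emph{anchored} in $\Omega_j$ when $\Omega_j$ meets $\up u$. If $u$ is not anchored, then $Mu$ vanishes on $\Omega_j$.

\emph{Step 1. If $u$ is anchored in $\Omega_j$, then $[u]\cap\Omega\subseteq\Omega_j$.} Take $w\in\Omega_j\cap\up u$ and $w_1\in\Omega_j\smallsetminus\Star(w)$. Every $u_1\in[u]$ satisfies $\Link(u_1)\subseteq\Star(w)$, so it is not adjacent to $w_1$. This proves the claim. By Lemma \ref{lem: blocks} over $\Q_p$, it follows that $Mu$ has non-zero image in $\Z_p^{\Omega_j}$ for every $p$.

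\emph{Step 2. If $u\neq v$ and $v$ is anchored in $\Omega_j$, then $u$ is not, and $g_j=1$.} If both were anchored, Step 1 and Lemma \ref{lem: blocks} would show that $Mu$ and $Mv$ have independent images in $\Z_p^{\Omega_j}$, against Lemma \ref{lem: dihedral}(1). Hence $g_j$ has zero image in $\Zh^{\Omega_j}$, while $gh$ satisfies the hypothesis of Lemma \ref{lem: dihedral}(2). So $g_j=1$.

\emph{Step 3. We have $\Omega(\psi(r))\subseteq\up\bar r$ for every $r\in V(\Gamma)$.} The set $\Omega(\psi(r))$ depends only on $u=\bar r$. Suppose that it contains a vertex $w\notin\up u$, and choose $v\in\Link(u)\smallsetminus\Star(w)$. After changing $r$ we may take an edge $rs$ above $uv$. For this edge $w$ lies in some $\Omega_j$, and $g_j\neq1$. If $\Omega_j=\{w\}$, then $w\in\supp Mu\subseteq\up u$, which is false. So $|\Omega_j|\geq2$. Choose $v_1\in[v]\cap\supp Mv\subseteq\Omega$. As $w\notin\Star(v)$, the vertex $v_1$ is not adjacent to $w$, and so $v_1\in\Omega_j$. Thus $v$ is anchored, and Step 2 gives the contradiction $g_j=1$.

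Now let $rs$ be any edge and let $|\Omega_j|\geq2$. If one of $u,v$ is not anchored, then $g_j=1$ or $h_j=1$ by Step 3. If both are anchored, then $u=v$ by Step 2. In that case $gh$ has image $2Mu$, and $S_j$ is abelian by Step 1 and Lemma \ref{lem: dihedral}(2). So every $S_j$ is abelian, and $g$ commutes with $h$. When $m_{rs}$ is odd, the Artin relation then gives $g=h$.
\end{proof}

\begin{theorem}[The right-angled quotient is canonical]\label{thm: canonical}
Let $\phi\colon A_\Gamma\to A_{\Gamma'}$ be an isomorphism, inducing $M$ on abelianisations. Then $\phi(K_\Gamma)=K_{\Gamma'}$. Moreover, $\Delta$ can be identified with $\Delta'$ in such a way that
\begin{enumerate}
\item $\Delta(2)=\Delta'(2)$, and $M\F_2^W=\F_2^W$ for every upper set $W$ of $\Delta(2)$;
\item $M\Zh^W=\Zh^W$ for every upper set $W$ of $\Delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
For each prime $p$ let $\tau_p$ be given by Corollary \ref{cor: pro-p}. Identify the graphs by $\tau_2$, so that (1) holds. For (2) it suffices to prove that every $\tau_p$ preserves every set $D=\down w$. Put $P=V\smallsetminus\Star(w)$. Then $D$ is the set of vertices with no neighbour in $P$.

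Suppose that there is a vertex $y\in\tau_p^{-1}D\smallsetminus D$. Let $T_D$ be the group of characters vanishing outside $D$, and let $\Y=\{\eta\circ M\mid\eta\in T_D\}$. For each prime $\ell$, the $\ell$-primary part of this divisible group consists of all $\ell$-primary characters vanishing outside $\tau_\ell^{-1}D$. So neither $w$ nor $y$ is constant on $\Y$. By Neumann's lemma there is $\eta\in T_D$ such that $\eta(w)\neq0$ and $\chi=\eta\circ M$ is generic in $\Y$. Fix a large prime $q$.

No edge is dead at $\chi$. By \eqref{eq: fox}, a derivation $A_\Gamma\to\K_\chi$ is given by a function $\delta$ on $V$ with $\lambda_u\delta(v)=\lambda_v\delta(u)$ for all edges $uv$. As $\lambda_w\neq0$, it is determined by its values on $P\cup\{w\}$. As $\lambda_y\neq0$, an edge from $y$ to $P$ imposes a non-trivial relation on these values. So the space of derivations has dimension at most $|P|$.

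On the other hand, $\eta$ vanishes on all neighbours of vertices of $P$. The indicator function of each vertex of $P$ therefore defines a derivation $G_\Delta\to\K_\eta$. A non-zero inner derivation is independent of these, because it does not vanish at $w$. Pulling back along the epimorphism $\psi\colon A_\Gamma\to A_{\Gamma'}\to G_\Delta$ gives $|P|+1$ independent derivations with values in $\K_\chi$. This contradiction proves (2).

By Lemma \ref{lem: factor}, $\psi$ induces an epimorphism $A_\Gamma/K_\Gamma=G_\Delta\to G_\Delta$. Finitely generated profinite groups are Hopfian \cite[Proposition 2.5.2]{RZ}, so $\ker\psi=K_\Gamma$, as required.
\end{proof}

\section{Characters occurring in the kernel}\label{sec: kernel}

The aim of this section is to find the edges of $\overline\Gamma$ inside the following subset of $T$.

\begin{definition}[The set $\V$]
Let $\V$ be the set of $\chi\in T$ such that, for all but finitely many primes $q$, there is a non-zero $A_\Gamma$-equivariant homomorphism $K_\Gamma\to\K_\chi$.
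\end{definition}

Choose a vertex of $\Gamma$ above each $u\in V$ and identify it with $u$. Let $Z\subseteq V$ and let $D$ be a set of edges of $\Gamma$. Put $\epsilon_u=0$ for $u\in Z$ and $\epsilon_u=1$ otherwise. We define a linear system $\mathcal S(Z,D)$. Its unknowns are $z_{uv}=-z_{vu}$ for the edges $uv$ of $\Delta$, and $\delta_s$ for $s\in V(\Gamma)\smallsetminus V$. We set $z_{uu}=\delta_u=0$ for $u\in V$. Its equations are
\begin{align}
\epsilon_uz_{vw}+\epsilon_vz_{wu}+\epsilon_wz_{uv}&=0&&\text{for each triangle $uvw$ of }\Delta,\tag{T}\\
z_{\bar r\bar s}+\epsilon_{\bar r}\delta_s-\epsilon_{\bar s}\delta_r&=0&&\text{for each even edge }rs\notin D,\tag{E}\\
\delta_r-\delta_s&=0&&\text{for each odd edge }rs\notin D.\tag{O}
\end{align}
For $\chi\in T$, let $Z(\chi)\subseteq V$ be its zero set and $D(\chi)$ the set of dead edges of $\Gamma$.

\begin{lemma}[Equations for $\V$]\label{lem: equations}
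A character $\chi$ lies in $\V$ if and only if $\mathcal S(Z(\chi),D(\chi))$ has a non-zero rational solution. The existence of a non-zero solution of $\mathcal S(Z,D)$ is preserved when $Z$ and $D$ are enlarged.
\end{lemma}

\begin{proof}
Let $F$ be the free group on $V(\Gamma)$, let $N=\ker(F\to G(\Delta))$, and let $\overline N$ be the closure of $N$ in the prosoluble completion of $F$. For a finite $\F_q[G_\Delta]$-module $B$, the map $H^*(G_\Delta,B)\to H^*(G(\Delta),B)$ is an isomorphism. This follows by induction on $|V|$, as in \cite[Theorem 3.15]{Lorensen}: compare the Mayer--Vietoris sequences of \eqref{eq: HNN} and of its abstract counterpart, using Theorem \ref{thm: CPZ}(1). The five-term exact sequences now show that every equivariant homomorphism $f\colon N\to\K_\chi$, whose image is necessarily finite, extends uniquely to $\overline N$. So we have to find those $f$ that vanish on the Artin relators.

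Take the Salvetti complex of $G(\Delta)$, which is aspherical \cite{Charney}. For each $s\notin V$ attach a $1$-cell $s$ and a $2$-cell along $s\bar s^{-1}$. The result is still aspherical, so the maps $f$ are its cellular $2$-cocycles with values in $\K_\chi$. Thus $f$ is given by the values $z_{uv}=f(uvu^{-1}v^{-1})$ and $\delta_s=f(s\bar s^{-1})$, subject only to (T) with $\lambda_u$ in place of $\epsilon_u$. Substitute $s=(s\bar s^{-1})\bar s$ in the Artin relators. The value of $f$ on the relator of an edge is then the first factor in \eqref{eq: fox} times the left side of (E) or (O), again with $\lambda_u$ in place of $\epsilon_u$.

If each coefficient $\epsilon_u$ is multiplied by a non-zero scalar $\nu_u$, then the solutions change by $z_{uv}\mapsto\nu_u\nu_vz_{uv}$ and $\delta_s\mapsto\nu_{\bar s}\delta_s$. Our system is therefore equivalent to $\mathcal S(Z(\chi),D(\chi))$ over $\K$. For large $q$ this has the same rank as over $\Q$, which proves the first claim.

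Enlarging $D$ removes equations. To enlarge $Z$, give the new vertices the coefficient $t\neq0$, which is harmless by rescaling. The maximal minors of the system then vanish for all $t\neq0$, and hence also for $t=0$.
\end{proof}

By a \emph{cocycle at $\chi$} we mean a non-zero rational solution $z$ of the equations (T) for $Z(\chi)$ that is supported on dead edges of $\Delta$.

\begin{corollary}[Cocycles]\label{cor: cocycles}\
\begin{enumerate}
\item If $\chi\in\V$ is regular, then there is a cocycle at $\chi$.
\item Let $z$ be a cocycle at $\chi$. If $\eta\in T$ vanishes on $Z(\chi)$ and all edges in the support of $z$ are dead at $\eta$, then $\eta\in\V$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the equations (O) force $\delta=0$, and then (E) says that $z$ is supported on dead edges. In (2), the pair $(z,0)$ solves $\mathcal S(Z(\chi),D(\eta))$, and $Z(\chi)\subseteq Z(\eta)$.
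\end{proof}

We write $u^*$ for the coordinate functional of a vertex $u$. Given a set of forms, let $L$ be the lattice of functionals $\Z^V\to\Z$ that kill them. Then $T_L=L\otimes\Q/\Z$ is the largest divisible subgroup of $T$ on which these forms vanish. As $L$ is defined by equations $d(u)=0$ and $d(u)=-d(v)$, it has a basis of $\{0,\pm1\}$-vectors with disjoint supports.

\begin{lemma}[Maximal flats]\label{lem: maximal}
Let $\Y$ be maximal among the flats contained in $\V$. Then $\Y$ is a coset of $T_L$, where $L=L(\Y)$ is the lattice defined by the forms that are constant on $\Y$.
\end{lemma}

\begin{proof}
Let $\chi$ be generic in $\Y$. Then $\Y\subseteq\chi+T_L$. By Remark \ref{rem: generic}, every $\eta\in\chi+T_L$ satisfies $Z(\eta)\supseteq Z(\chi)$ and $D(\eta)\supseteq D(\chi)$. So $\chi+T_L\subseteq\V$ by Lemma \ref{lem: equations}.
\end{proof}

\begin{definition}[Flats of edges]
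An edge $e=ab$ of $\overline\Gamma$ is \emph{heavy} if $k_e\geq2$ and \emph{long} if $k_e\geq3$. We identify $e$ with the set $\{a,b\}$ and put $J_e=\Star(a)\cap\Star(b)$. For a non-zero $\zeta\in\Q/\Z$ with $k_e\zeta=0$, let
\[\Y(e,\zeta)=\{\chi\mid\chi(a+b)=\zeta,\ \chi=0\text{ on }J_e\smallsetminus e\}.\]
This is a coset of $T_{L_e}$, where $L_e$ is spanned by $a^*-b^*$ and the $u^*$ with $u\notin J_e$. If $e=ab$ and $f=bc$ are heavy sides of a triangle $abc$, let
\[\Y(e,f)=\{\chi\mid\chi(a+b)=1/k_e,\ \chi(b+c)=1/k_f,\ \chi=0\text{ on }(J_e\cup J_f)\smallsetminus\{a,b,c\}\}.\]
\end{definition}

The flats $\Y(e,f)$ are what relates edges with coprime values of $k$.

\begin{lemma}[Edges give maximal flats]\label{lem: edge flats}\
\begin{enumerate}
\item The flats $\Y(e,\zeta)$ and $\Y(e,f)$ are maximal flats of $\V$.
\item If $\theta\in T$ is killed by a prime power and $\theta+T_{L_e}\subseteq\V$, then $\theta+T_{L_e}$ is one of the $\Y(e,\zeta)$.
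\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Y$ be one of these flats. At a generic point, a cocycle is given by $z_{ba}=1$ in the first case and by $z_{ba}=z_{bc}=1$ in the second, with $z$ zero on all other edges. So $\Y\subseteq\V$ by Corollary \ref{cor: cocycles}(2).

Let $\Y\subseteq\Y_1\subseteq\V$ be a flat, with generic point $\chi$. The only forms with a non-zero constant value on $\Y$ are $a+b$ and, in the second case, $b+c$. So $\chi$ is regular, and there is a cocycle at $\chi$ supported in $\{e\}$, respectively $\{e,f\}$. In the second case, (T) for $abc$ shows that both edges occur. The other equations (T) force $\chi$ to vanish on the remaining vertices of $J_e$, respectively $J_e\cup J_f$. By Remark \ref{rem: generic}, all the forms defining $\Y$ are constant on $\Y_1$, so $\Y_1=\Y$.

(2) A generic $\chi\in\theta+T_{L_e}$ is regular, so there is a cocycle $z$ at $\chi$. A dead edge $uv\neq e$ has both endpoints in $J_e\smallsetminus e$. Since $\chi(a)\neq0$, equation (T) for $auv$ gives $z_{uv}=0$. So $z$ is supported on $e$. Hence $e$ is dead, and $\chi$ vanishes on $J_e\smallsetminus e$ by (T).
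\end{proof}

\section{Recovering the graph from finite quotients}\label{sec: graph}

Fix an isomorphism $\phi\colon A_\Gamma\to A_{\Gamma'}$ and identify $\Delta$ with $\Delta'$ as in Theorem \ref{thm: canonical}. Then $k$ and $k'$ are two labellings of $\Delta$ that agree modulo $2$. Everything we prove about $\phi$ also applies to $\phi^{-1}$.

For a character or a functional $d$ on $\Zh^V$, put $\mu(d)=d\circ M^{-1}$. Since $\phi(K_\Gamma)=K_{\Gamma'}$, we have $\mu(\V)=\V'$, so $\mu$ takes maximal flats to maximal flats. If $\mu(T_L)=T_{L'}$, then taking annihilators twice gives $\mu(\Zh L)=\Zh L'$.

We say that $J\subseteq V$ \emph{corresponds} to $J'$ if $M\Zh^J=\Zh^{J'}$. This relation respects intersections. When it holds, $\mu$ induces an isomorphism $\mu_p$ from the functionals on $\F_p^J$ to the functionals on $\F_p^{J'}$. For $B\subseteq J$, let $B^*$ be the span of the $u^*$ with $u\in B$. For $B'\subseteq J'$ we have
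\begin{equation}\label{eq: count}
\mu_p(B^*)=B'^*\ \text{ and }\ M\F_p^W=\F_p^W\quad\Longrightarrow\quad|B\cap W|=|B'\cap W|,
\end{equation}
because $|B\cap W|$ is the dimension of the restriction of $B^*$ to $\F_p^{J\cap W}$.

\subsection*{Matching the long edges}

\begin{lemma}[Image of the flat of an edge]\label{lem: image}
Let $e$ be a heavy edge of $\overline\Gamma$. Then $J_e$ corresponds to a set $J'$, and there are disjoint non-empty sets $X,Y\subseteq J'$ with the following properties.
\begin{enumerate}
\item $\mu(T_{L_e})=T_{L'}$, where $L'$ is spanned by $d=\sum_{x\in X}x^*-\sum_{y\in Y}y^*$ and the $u^*$ with $u\notin J'$.
\item Let $\zeta$ have prime power order and let $\chi$ be generic in $\mu(\Y(e,\zeta))$. Then $Z(\chi)=J'\smallsetminus(X\cup Y)$, and there is a cocycle at $\chi$ whose support is the set $E(X,Y)$ of all edges between $X$ and $Y$.
\end{enumerate}
\end{lemma}

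\begin{proof}
Let $e=ab$, take $\zeta$ of prime power order, and put $\Y'=\mu(\Y(e,\zeta))$. This is a maximal flat of $\V'$, and $L'=L(\Y')$ does not depend on $\zeta$. Fix a prime $p$ and work over $\Q_p$. Let $U$ be the span of $a+b$ and $J_e\smallsetminus e$. It is a hyperplane of $C(a+b)=\Q_p^{J_e}$, and $MU$ is spanned by the forms that are constant on $\Y'$.

The vector $\alpha=M(a+b)$ commutes with each of these forms. By \eqref{eq: clique}, its support lies in the star of each vertex occurring in them. As $\alpha$ is a combination of these forms, $\supp\alpha$ is a clique. Hence $M\Q_p^{J_e}=C(\alpha)=\Q_p^{J'}$ for some set $J'$. Since $MU$ is a hyperplane of $\Q_p^{J'}$, the lattice $L'$ is as in (1), except that for now one of $X,Y$ may be empty and $J'$ may depend on $p$.

The vector $Ma\in\Q_p^{J'}$ is not killed by $d$ and commutes with every vertex of $J'$. So its support contains a vertex $o\in X\cup Y$ that is adjacent to all other vertices of $J'$. We may assume that $o\in X$.

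Let $\chi$ be generic in $\Y'$. It is non-zero on $X\cup Y$ and outside $J'$. It is regular because $\mu(\zeta a^*)\in\Y'$, so there is a cocycle $z$ at $\chi$; call its support $\mathcal F$. If $uv\in\mathcal F$, then $u+v$ is constant on $\Y'$, so $u,v\in J'$ and $d(u)=-d(v)$. If moreover $o\notin\{u,v\}$, then (T) for $ouv$ shows that $ou$ or $ov$ lies in $\mathcal F$, so $d(u)\neq0$. Therefore $\mathcal F\subseteq E(X,Y)$ and $Y\neq\varnothing$. It follows that $J'=\{u\mid u^*\notin L'\}$ does not depend on $p$, and so $J_e$ corresponds to $J'$.

Let $L''\supseteq L'$ be the lattice defined by the vertices of $Z(\chi)$ and the forms $u+v$ with $uv\in\mathcal F$. By Corollary \ref{cor: cocycles}(2) we have $\chi+T_{L''}\subseteq\V'$, so $L''=L'$ by maximality. Thus every vertex of $J'$ lies in $Z(\chi)$ or on an edge of $\mathcal F$. This determines $Z(\chi)$, and shows that every $y\in Y$ lies on an edge of $\mathcal F$. Finally, (T) gives $z_{xy}=z_{oy}$ for every edge $xy$ with $x\in X$ and $y\in Y$. Hence $\mathcal F=E(X,Y)$.
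\end{proof}

\begin{lemma}[Long edges]\label{lem: long}
There is a bijection $e\mapsto e'$ from the long edges of $\overline\Gamma$ to those of $\overline{\Gamma'}$ such that
\begin{enumerate}
\item $\mu(T_{L_e})=T_{L_{e'}}$, and $J_e$ corresponds to $J_{e'}$;
\item $k_e=k'_{e'}$;
\item $\mu_p(e^*)=e'^*$ on $J_e$, for every prime $p$ dividing $k_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=ab$ be long and use the notation of Lemma \ref{lem: image}. Choose a prime power $n\geq3$ dividing $k_e$, let $\zeta=1/n$, and put $\theta=\mu(\zeta a^*)$. By Lemma \ref{lem: edge flats}, exactly $n-1$ cosets of $T_{L'}$ lie in $\V'$ and contain a character killed by $n$. They are the flats $j\theta+T_{L'}$ with $0<j<n$. By Lemma \ref{lem: image}(2), each edge $xy\in E(X,Y)$ is dead on all of them. So $\theta(x+y)$ has order $n$, and $n$ divides $k'_{xy}$.

Let $\eta$ be any character killed by $n$ whose support is exactly $Y$. Every edge of $E(X,Y)$ is dead on $\eta+T_{L'}$, so this flat lies in $\V'$ by Corollary \ref{cor: cocycles}(2). Since $X\neq\varnothing$, different $\eta$ give different flats. Hence $(n-1)^{|Y|}\leq n-1$, and $|Y|=1$. In the same way $|X|=1$.

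So $E(X,Y)$ consists of one long edge $e'$. By (T), a generic point of $\mu(\Y(e,\zeta))$ vanishes on $J_{e'}\smallsetminus e'$. This flat is therefore contained in some $\Y(e',\zeta')$, and equals it by maximality. Thus $L'=L_{e'}$ and $J'=J_{e'}$. An edge is determined by its lattice, so $\phi^{-1}$ provides the inverse of $e\mapsto e'$. This proves (1).

By Lemma \ref{lem: edge flats}, the number of cosets of $T_{L_e}$ that lie in $\V$ and contain a $p$-primary character is one less than the $p$-part of $k_e$. This proves (2). If $p$ divides $k_e$, a character $\eta$ killed by $p$ vanishes on $J_e\smallsetminus e$ if and only if $\eta\in T_{L_e}$ or $\eta+T_{L_e}\subseteq\V$. This condition is preserved by $\mu$, which proves (3).
\end{proof}

If $e=ab$ and $e'=a'b'$, then part (1) gives
\begin{equation}\label{eq: difference}
\mu_2(a^*+b^*)=a'^*+b'^*\quad\text{on }J_e.
\end{equation}

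\subsection*{Matching the vertices}

The counting argument above fails for edges with $k_e=2$. These edges will be recovered from $\Delta(2)$, so we have to locate the long edges modulo $2$.

\begin{lemma}[Change of prime]\label{lem: triangle}
Let $abc$ be a triangle of $\overline\Gamma$ with $e=ab$ long and $f=bc$ heavy, and let $J=J_e\cap J_f$ correspond to $J'$. Then $e'\subseteq J'$ and $\mu_2(e^*)=e'^*$ on $J$.
\end{lemma}

\begin{proof}
The lattices of the maximal flats $\Y(f,1/k_f)$ and $\Y(e,f)$ restrict on $J$ to $\Z d_1$ and $\Z d_2$, where $d_1=b^*-c^*$ and $d_2=b^*-c^*-a^*$. The lattices of their images restrict on $J'$ to lattices of rank one, and by Lemma \ref{lem: maximal} these are generated by $\{0,\pm1\}$-vectors. So on $J'$ each $\mu(d_i)$ is such a vector times a unit of $\Zh$. In particular, the support of $\mu_p(d_i)$ does not depend on $p$.

For $p$ dividing $k_e$, the difference $\mu_p(d_1)-\mu_p(d_2)=\mu_p(a^*)$ is supported in $e'$, by Lemma \ref{lem: long}(3). So the two supports agree outside $e'$. Over $\F_2$ a vector is determined by its support, and hence $\mu_2(a^*)$ is supported in $e'$. By \eqref{eq: difference}, so is $\mu_2(b^*)$. These two functionals are independent, and the lemma follows.
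\end{proof}

Write $u\preceq v$ if $u\leq v$ both in $\Delta$ and in $\Delta(2)$, and write $\approx$ for the associated equivalence relation. An upper set for $\preceq$ is a union of intersections of upper sets of the two graphs. By Theorem \ref{thm: canonical}, $M\F_2^W=\F_2^W$ for every such set $W$. We call a map between subsets of $V$ \emph{admissible} if it keeps each vertex in its $\approx$-class.

\begin{lemma}[Endpoints]\label{lem: endpoints}
For every long edge $e$ there is an admissible bijection $e\to e'$.
\end{lemma}

\begin{proof}
Suppose that $k_e$ is even, or that $e$ lies in a triangle with another heavy edge of $\overline\Gamma$, or that $e'$ does so in $\overline{\Gamma'}$. By Lemma \ref{lem: long}(3) or Lemma \ref{lem: triangle}, we can apply \eqref{eq: count} with $p=2$. So $|e\cap W|=|e'\cap W|$ for every upper set $W$ for $\preceq$. Each class is the difference of two nested upper sets, and the claim follows.

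Suppose that none of these conditions holds. By \eqref{eq: difference}, an upper set for $\preceq$ misses $e$ if and only if it misses $e'$. So $e$ and $e'$ generate the same lower set, and each maximal class of this lower set meets both edges. If there are two maximal classes, we are done. Otherwise we can write $e=ab$ and $e'=a'b'$ with $a\approx a'$, $b\preceq a$ and $b'\preceq a'$.

Apply \eqref{eq: count} to the upper sets of $\Delta$, with a prime dividing $k_e$. It shows that $e$ and $e'$ meet each class of $\Delta$ in equally many vertices, so $b$ and $b'$ are equivalent in $\Delta$. Since $b\leq a$, every edge $f\neq e$ at $b$ lies in a triangle with $e$, and so $k_f=1$. As $k_e$ is odd, $b$ has the same link in $\Delta(2)$ as in $\Delta$. The same is true of $b'$. Therefore $b\approx b'$.
\end{proof}

\begin{lemma}[Common vertices]\label{lem: common}
If distinct long edges $e,f$ share a vertex $b$, then $e',f'$ share a vertex $b'\approx b$. Three long edges forming a triangle are sent to a triangle.
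\end{lemma}

\begin{proof}
Let $e=ab$ and $f=bc$, and work on $J=J_e\cap J_f$. If $a$ and $c$ are adjacent, then $\mu_2(b^*)$ is supported in $e'$ by Lemma \ref{lem: triangle}. If they are not, then $a\notin J$, and the same follows from \eqref{eq: difference}. By symmetry this non-zero functional is also supported in $f'$. So $e'\cap f'=\{b'\}$ and $\mu_2(b^*)=b'^*$. By \eqref{eq: count}, $b'\approx b$.

For a triangle $abc$ of long edges, define $a'$ in the same way and restrict to $J_{ab}\cap J_{bc}\cap J_{ca}$. There $a^*\neq b^*$, so $a'\neq b'$. The three image edges meet pairwise and have no common vertex, so they form a triangle.
\end{proof}

We can now finish as in Whitney's theorem on line graphs \cite{Whitney}.

\begin{theorem}[Soluble quotients]\label{thm: soluble}
Let $\Gamma$ and $\Gamma'$ be labelled graphs. If $A(\Gamma)$ and $A(\Gamma')$ have isomorphic prosoluble completions, then $\overline\Gamma\cong\overline{\Gamma'}$ as labelled graphs.
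\end{theorem}

\begin{proof}
Call a vertex a \emph{hub} if it lies on at least two long edges. By Lemma \ref{lem: common}, applied to $\phi$ and to $\phi^{-1}$, the images of the long edges at a hub $b$ meet pairwise and contain no triangle. So they have a unique common vertex $\pi(b)$, and $\pi(b)\approx b$. The same construction for $\phi^{-1}$ inverts $\pi$. Thus $\pi$ is an admissible bijection between the two sets of hubs, and a hub $b$ lies on a long edge $e$ if and only if $\pi(b)\in e'$.

By Lemma \ref{lem: endpoints}, on each long edge $e$ we can extend $\pi$ to an admissible bijection $e\to e'$. These extensions do not conflict, since a vertex that is not a hub lies on at most one long edge. We obtain an admissible bijection between two subsets of $V$, and we extend it to an admissible permutation $\pi$ of $V$.

Being admissible, $\pi$ is an automorphism of $\Delta$ and of $\Delta(2)$. It takes the long edges of $\overline\Gamma$ onto those of $\overline{\Gamma'}$, and it preserves their labels by Lemma \ref{lem: long}(2). On any other edge, $k$ equals $1$ or $2$ according to whether or not the edge lies in $\Delta(2)$, and likewise for $k'$. So $\pi$ preserves all labels.
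\end{proof}

\begin{theorem}[Profinite rigidity]\label{thm: profinite}
Let $\Gamma$ be an even labelled graph and let $\Gamma'$ be any labelled graph. Then $A(\Gamma)$ and $A(\Gamma')$ have isomorphic profinite completions if and only if $\Gamma\cong\Gamma'$ as labelled graphs.
\end{theorem}

\begin{proof}
Suppose that the profinite completions are isomorphic. Then so are their maximal prosoluble quotients, and $\Gamma\cong\overline{\Gamma'}$ by Theorem \ref{thm: soluble}. We exclude odd edges by the argument of \cite{Liu}. The natural map $\widehat{A(\Gamma')}\to\widehat{A(\overline{\Gamma'})}$ is an epimorphism between isomorphic finitely generated profinite groups, so it is injective. The endpoints of an odd edge would therefore be equal in every finite quotient of $A(\Gamma')$. But they are distinct in the Coxeter group of $\Gamma'$, which is residually finite. So $\Gamma'=\overline{\Gamma'}$. The converse is clear.
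\end{proof}

\begin{example}\label{ex: sharp}
Consider the paths of length two with labels $(4,6)$ and $(2,12)$. The pro-$p$ completion of an even Artin group depends only on the $p$-parts of the numbers $k_e$ \cite[Theorem B]{ELMP}. So these two groups have isomorphic pro-$p$ completions for every $p$, compare \cite[Section 6]{BGP}. Hence nilpotent quotients do not suffice in Theorem \ref{thm: soluble}.

The braid group on five strands has perfect commutator subgroup, so it has the same soluble quotients as $\Z$. Hence soluble quotients do not suffice in Theorem \ref{thm: profinite}.
\end{example}

\section{Actions on trees and the \texorpdfstring{$\Sigma^1$}{Sigma1}-conjecture}\label{sec: sigma}

We now work with abstract groups. The following lemma is well known, see \cite{BNS,Brown}, and we include its proof for completeness.

\begin{lemma}[Infinitely generated kernels]\label{lem: tree}
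Let $A$ be finitely generated and let $\chi\colon A\to\Z$ be an epimorphism whose kernel $N$ is not finitely generated. After possibly replacing $\chi$ by $-\chi$, there is a vertex-transitive action of $A$ on a tree $\mathcal T$, not a line, with an integer height function $h$ such that
\begin{enumerate}
\item $h(gv)=h(v)+\chi(g)$ for all $g\in A$ and all vertices $v$;
\item the heights of adjacent vertices differ by $1$, and each vertex has exactly one higher neighbour.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A=\langle t,E\rangle$ with $\chi(t)=1$ and $E\subseteq N$ finite, and put $E_i=t^iEt^{-i}$. Suppose that $\langle E_i\mid i\geq0\rangle=N=\langle E_i\mid i\leq0\rangle$. Then for large $n$ the subgroup $\langle E_0,\dots,E_n\rangle$ contains $E_{-1}$ and $E_{n+1}$. It is thus normalised by $t$ and equals $N$, a contradiction.

After replacing $(\chi,t)$ by $(-\chi,t^{-1})$ if necessary, we have $B=\langle E_i\mid i\leq0\rangle\neq N$. Then $t^{-1}Bt$ is a proper subgroup of $B$, and $N=\bigcup_it^iBt^{-i}$. Let $\mathcal T$ be the Bass--Serre tree of this ascending HNN extension. Its vertices are the cosets $gB$, the height of $gB$ is $\chi(g)$, and its higher neighbour is $gtB$.
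\end{proof}

\begin{theorem}[A parity obstruction]\label{thm: parity}
Let $\Gamma$ be a labelled graph with $V(\Gamma)=X\sqcup Y$, where $X$ and $Y$ span connected subgraphs and every edge between $X$ and $Y$ has even label. Suppose that one such edge $x_0y_0$ has label $2k$ with $k$ odd, and that $x_0$ is joined to $y_0$ by a path of edges between $X$ and $Y$ that all have label $4$. Then the homomorphism $\chi\colon A(\Gamma)\to\Z$ equal to $-1$ on $X$ and to $1$ on $Y$ has finitely generated kernel.
\end{theorem}

\begin{proof}
Suppose not. Changing the sign of $\chi$ amounts to interchanging $X$ and $Y$, so we may take a tree $\mathcal T$ as in Lemma \ref{lem: tree}. The group fixes the end of $\mathcal T$ at height $+\infty$. An element $g$ with $\chi(g)\neq0$ is therefore hyperbolic, and its axis runs to this end and has one vertex at each height.

If $rs$ is an edge inside $X$ or inside $Y$, then $(rs)^{m_{rs}}$ is hyperbolic and commutes with $r$ and $s$. So $r$ and $s$ have the same axis. By connectedness, the vertices of $X$ have a common axis $L_X$ and those of $Y$ have a common axis $L_Y$. These lines are distinct, since otherwise $\mathcal T$ would contain an invariant line. So they meet in an ascending ray. Let $o$ be its lowest vertex, and let $b_X\in L_X$ and $b_Y\in L_Y$ be the two distinct vertices immediately below $o$.

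Let $xy$ be an edge with label $2l$, where $x\in X$ and $y\in Y$. We have $yb_Y=o$ and $xo=b_X$. The element $(xy)^l$ commutes with $y$ and preserves heights, so it fixes $L_Y$ pointwise. Thus
\begin{equation}\label{eq: branches}
xy\,b_Y=b_X\qquad\text{and}\qquad(xy)^l\,b_Y=b_Y.
\end{equation}
For $l=2$ this gives $xy\,b_X=b_Y$, that is, $yb_X=x^{-1}b_Y$.

Attach the vertex $x^{-1}b_Y$ of $\mathcal T$ to each $x\in X$, and the vertex $yb_X$ to each $y\in Y$. We have just seen that this function is constant along the given path. With $x_0\in X$ and $y_0\in Y$ we obtain $x_0y_0\,b_X=b_Y$, so $x_0y_0$ interchanges $b_X$ and $b_Y$. As $k$ is odd, $(x_0y_0)^k\,b_Y=b_X$. This contradicts \eqref{eq: branches}.
\end{proof}

\begin{corollary}[The $\Sigma^1$-conjecture is false]\label{cor: sigma}
Let $\Gamma$ be the complete graph on $x_1,x_2,y_1,y_2$ in which $x_1x_2$ and $y_1y_2$ have label $2$, the edge $x_2y_2$ has label $6$, and the other three edges have label $4$. The character with $\chi(x_i)=-1$ and $\chi(y_i)=1$ has disconnected living subgraph, but $[\chi]\in\Sigma^1(A(\Gamma))$.
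\end{corollary}

\begin{proof}
The living subgraph consists of the disjoint edges $x_1x_2$ and $y_1y_2$. Theorem \ref{thm: parity} applies to the edge $x_2y_2$ and the path $x_2,y_1,x_1,y_2$. So $\ker\chi$ is finitely generated, and $[\chi]\in\Sigma^1(A(\Gamma))$ by \cite{BNS}.
\end{proof}

We do not determine $\Sigma^1$ for all Artin groups. The following example shows that any description of it must involve the arithmetic of the even labels.

\begin{example}
Replace the label $6$ in Corollary \ref{cor: sigma} by $2k$ with $k\geq2$. The living subgraph of $\chi$ does not change. If $k$ is even, then $x_i\mapsto x$, $y_i\mapsto y$ defines an epimorphism onto $\langle x,y\mid(xy)^2\rangle\cong\Z*\Z/2$. It takes $\ker\chi$ onto a free product of infinitely many groups of order two. Together with Theorem \ref{thm: parity}, this shows that $\ker\chi$ is finitely generated if and only if $k$ is odd.
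\end{example}

\begin{thebibliography}{HNRSV26}

\bibitem[Alm18]{Almeida}
K.~Almeida. The BNS-invariant for Artin groups of circuit rank 2. {\em J. Group Theory}, 21, 2018.

\bibitem[AK15]{AK}
K.~Almeida and D.~Kochloukova. The $\Sigma^1$-invariant for Artin groups of circuit rank 1. {\em Forum Math.}, 27, 2015.

\bibitem[BNS87]{BNS}
R.~Bieri, W.~D. Neumann, and R.~Strebel. A geometric invariant of discrete groups. {\em Invent. Math.}, 90, 1987.

\bibitem[BGP22]{BGP}
R.~Blasco-Garc\'ia and L.~Paris. On the isomorphism problem for even Artin groups. {\em J. Algebra}, 2022. arXiv:1909.00572.

\bibitem[Bro87]{Brown}
K.~S. Brown. Trees, valuations, and the Bieri--Neumann--Strebel invariant. {\em Invent. Math.}, 90, 1987.

\bibitem[CPZ23]{CPZ}
M.~Casals-Ruiz, M.~Pintonello, and P.~Zalesskii. Pro-$\mathcal C$ RAAGs. Numbering as in the arXiv version of November 2023.

\bibitem[Cha07]{Charney}
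R.~Charney. An introduction to right-angled Artin groups. {\em Geom. Dedicata}, 125, 2007.

\bibitem[DPS09]{DPS}
A.~Dimca, \c{S}.~Papadima, and A.~Suciu. Topology and geometry of cohomology jump loci. {\em Duke Math. J.}, 148, 2009.

\bibitem[Dro87]{Droms}
C.~Droms. Isomorphisms of graph groups. {\em Proc. Amer. Math. Soc.}, 100, 1987.

\bibitem[Esc25]{Escartin}
M.~Escart\'in Ferrer. On the $\Sigma^1$ and $\Sigma^2$-invariants of Artin groups. Preprint, 2025.

\bibitem[ELMP26]{ELMP}
M.~Escart\'in Ferrer, G.~Leoni, and C.~Mart\'inez P\'erez. Cohomology rings and $p$-local behavior of even Artin groups. arXiv:2606.30558.

\bibitem[GHP26]{GHP}
F.~Gavazzi, I.~Haladjian, and L.~Paris. Smallest quotients and profinite rigidity of irreducible spherical type Artin groups. arXiv:2609.25940.

\bibitem[GH17]{GH}
D.~Groves and M.~Hull. Abelian splittings of right-angled Artin groups. {\em Adv. Stud. Pure Math.}, 73, 2017.

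\bibitem[HNRSV26]{HNRSV}
S.~Hughes, T.~Ng, K.~Ragosta, N.~Scherich, and Y.~Verberne. Spherical and affine Artin groups, finite quotients, and the isomorphism problem. arXiv:2609.27171.

\bibitem[KMNR80]{KMNR}
K.~H. Kim, L.~Makar-Limanov, J.~Neggers, and F.~W. Roush. Graph algebras. {\em J. Algebra}, 64, 1980.

\bibitem[Koc21]{Koch}
D.~Kochloukova. On the Bieri--Neumann--Strebel--Renz $\Sigma^1$-invariant of even Artin groups. {\em Pacific J. Math.}, 312, 2021.

\bibitem[KW16]{KW}
R.~Kropholler and G.~Wilkes. Profinite properties of RAAGs and special groups. {\em Bull. Lond. Math. Soc.}, 48, 2016.

\bibitem[Liu26]{Liu}
Z.~Liu. Finite quotients of right-angled Artin groups. arXiv:2609.21946.

\bibitem[Lor08]{Lorensen}
K.~Lorensen. Groups with the same cohomology as their profinite completions. {\em J. Algebra}, 320, 2008. arXiv:0802.0118.

\bibitem[MMV01]{MMV}
J.~Meier, H.~Meinert, and L.~VanWyk. On the $\Sigma$-invariants of Artin groups. {\em Topology Appl.}, 110, 2001.

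\bibitem[MV95]{MV}
J.~Meier and L.~VanWyk. The Bieri--Neumann--Strebel invariants for graph groups. {\em Proc. London Math. Soc.}, 71, 1995.

\bibitem[RZ10]{RZ}
L.~Ribes and P.~Zalesskii. {\em Profinite groups}. Springer, second edition, 2010.

\bibitem[Whi32]{Whitney}
H.~Whitney. Congruent graphs and the connectivity of graphs. {\em Amer. J. Math.}, 54, 1932.

\end{thebibliography}

\end{document}
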